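\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\hat{\mathcal O}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Strong toroidalization of morphisms of quasi-excellent schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f:X\to Y$ be a dominant morphism of finite type between regular schemes of characteristic zero, each carrying a simple normal crossing (SNC) divisor. One calls $f$ toroidal when, up to a smooth morphism, it is given by monomials in local equations of these divisors (Definition \ref{tor}). A toroidalization of $f$ is a commutative diagram
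\begin{equation}\label{square}
\begin{array}{rcl}
X_1&\stackrel{f_1}{\rightarrow}&Y_1\\
\Phi\downarrow&&\downarrow\Psi\\
X&\stackrel{f}{\rightarrow}&Y
\end{array}
\end{equation}
in which $f_1$ is toroidal and $\Phi$, $\Psi$ are products of blow ups of regular centers. In a strong toroidalization, one starts with divisors outside of which $f$ is smooth, and each center has to lie in their preimage and make SNCs with it. Problem 6.2.1 of \cite{AKMW} asks for such diagrams for varieties. It also asks whether they can be chosen functorially, and without changing an open set above which $f$ is already toroidal.

Cutkosky \cite{C1} proved strong toroidalization for birational morphisms of nonsingular projective 3-folds over an algebraically closed field of characteristic zero. He also treated morphisms from 3-folds to surfaces \cite{C2} and all dominant morphisms of 3-folds \cite{C3}. These proofs use the geometry of varieties, such as general hyperplane sections.

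Resolution of singularities \cite{T1}, \cite{T2} and weak factorization \cite{AT} are known for all quasi-excellent $\Q$-schemes. We prove strong toroidalization in this generality. Such a scheme need not be of finite type over a field, and its local rings need not have enough derivations. \emph{All schemes in this paper are noetherian, separated, quasi-excellent $\Q$-schemes of finite dimension.} A possible blow up is the blow up of a regular center which makes SNCs with the current divisor; the exceptional divisor is then added to that divisor.

\begin{Theorem}\label{main}
Suppose that $f:X\to Y$ is a morphism of finite type of regular schemes, such that every component of $X$ dominates a component of $Y$. Let $D_X$ and $D_Y$ be SNC divisors with $f^{-1}(D_Y)\subset D_X$. Let $V\subset Y$ be the largest open set above which $f$ is toroidal, and $U\subset V$ the largest one above which $f$ is also flat. Then there is a diagram (\ref{square}) in which $\Phi$ and $\Psi$ are products of possible blow ups and $f_1$ is toroidal for the resulting divisors. Moreover:
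\begin{enumerate}
\item[1.] No center meets the preimage of $U$.
\item[2.] Above $V$, every center is a union of strata of the current divisor.
\item[3.] The two sequences of blow ups commute with base change by surjective regular morphisms $Y'\to Y$.
\end{enumerate}
\end{Theorem}

If $D_X=f^{-1}(D_Y)$ contains the locus where $f$ is not smooth, then $U\supset Y-D_Y$ and the toroidalization is strong. So the main theorem of \cite{C1} holds with no ground field, and with no assumption on the dimension, birationality, projectivity or properness. For singular schemes we obtain the following statement.

\begin{Theorem}\label{singular}
Suppose that $f:X\to Y$ is a dominant morphism of finite type of integral schemes, which is smooth above a regular open set $U\subset Y$. Then $f$ has a toroidalization whose centers lie above $Y-U$.
\end{Theorem}

Quasi-excellence cannot be weakened here: a noetherian scheme over which all finite integral schemes have resolutions is quasi-excellent \cite[7.9.5]{EGA}.

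The first half of the proof of Theorem \ref{main} concerns the source alone.

\begin{Theorem}\label{prep}
In the situation of Theorem \ref{main}, there is a product of possible blow ups $X'\to X$ such that all nonzero Fitting ideals of the module of relative logarithmic differentials of $X'\to Y$ are invertible and supported on $D_{X'}$.
\end{Theorem}

These Fitting ideals are studied in \cite{BBGM} for resolutions of 3-folds, and the first two are treated locally in all dimensions in \cite{J}.

Several results in all dimensions are available if less is asked of $\Phi$ and $\Psi$. Arbitrary modifications are allowed in \cite{AK}, and stack theoretic modifications, with an arbitrary blow up of a quasi-excellent base, in \cite{ATW}. Local blow ups are used in \cite{C4} and \cite{BB}. Locally toroidal morphisms are toroidalized in \cite{Ah}.

We give two consequences for birational morphisms of 3-folds. The first uses the recent proof by Tschinkel and Zhang \cite{TZ} of Oda's conjecture in dimension three, and extends their strong factorization theorem for projective 3-folds.

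\begin{Corollary}\label{factor}
Suppose that $f:X\to Y$ is a proper birational morphism of regular schemes of dimension at most three, which is an isomorphism above an open set $U$. Then there is $Z\to X$ such that both $Z\to X$ and $Z\to Y$ are products of blow ups of regular centers lying above $Y-U$.
\end{Corollary}

The second shows that $U$ cannot be replaced by $V$ in 1 of Theorem \ref{main}. Thus the question on preserving toroidal open sets has a negative answer in general.

\begin{Proposition}\label{example}
There are a birational morphism $f:X\to\mathbf P^3_{\mathbf C}$ of nonsingular projective 3-folds and a point $q$ with the following properties. The morphism $f$ admits a toroidal structure above $\mathbf P^3-\{q\}$, but it has no toroidalization in which $\Phi$ and $\Psi$ are isomorphisms above $\mathbf P^3-\{q\}$.
\end{Proposition}

We prove nothing in positive or mixed characteristic, and we do not prove strong factorization beyond dimension three.

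Our inductions count linearly independent formal vector fields which preserve the data. Such fields lift to a functorial principalization, and principalizing an ideal of order one creates another one. Some ingredients are borrowed. The ideals $\sum H^jI_j$ below are versions of W{\l}odarczyk's homogenized ideals \cite{W}. Orders along relative logarithmic derivations appear in \cite{BB} and \cite{ATW}. Localization at the generic points of a bad locus, followed by algebraization, is Temkin's method \cite{T1}, \cite{T2}, and Lemma \ref{alg} follows an argument of \cite{BMT}. We need principalization by possible blow ups on quasi-excellent schemes, which \cite{T2} does not provide, so we prove it in Section 4.

\section{Notation}

A \emph{pair} is a regular scheme $X$ with an SNC divisor $D_X=D_1+\dots+D_l$, given as an ordered list of regular, possibly disconnected, divisors. A \emph{stratum} is a connected component of an intersection of some of the $D_i$. A \emph{possible center} is a nowhere dense closed subscheme $C$ such that, at each point of $C$, both $C$ and the $D_i$ through the point are defined by subsets of one regular system of parameters. We allow $C$ to be a divisor, and do not require $C\subset D_X$. The blow up of $C$ is a pair, with the strict transforms of the $D_i$ followed by the exceptional divisor. A \emph{morphism of pairs} is a morphism as in Theorem \ref{main}.

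We write $\cO_p$, $\hO_p$, $k(p)$ for the local ring of a point, not necessarily closed, its completion and its residue field. A \emph{monomial} at $p$ is a unit times a product of powers of local equations of the $D_i$. An ideal sheaf is \emph{monomial} if it is locally generated by one monomial, and \emph{toroidal} if it is locally generated by monomials. Ideal sheaves are nonzero on each component unless we say otherwise, so each has a largest monomial factor. If a product of ideals is monomial, so is each factor.

A morphism is \emph{regular} if it is flat with geometrically regular fibers. A regular ring homomorphism is a filtered colimit of smooth ones \cite{P}. Quasi-excellence gives that $\cO_p\to\hO_p$ is regular. If $x_1,\dots,x_r$ are the equations of the $D_i$ through $p$, then $\Q[x_1,\dots,x_r]\to\cO_p$ is regular, as one sees after completion.

On a scheme of finite type over a regular local ring $(A,\fm)$, an ideal is \emph{vertical} if it contains a power of $\fm$. An \emph{extension} of $A$ is a regular local homomorphism $A\to A'$ such that $\fm A'$ is the maximal ideal.

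\section{Toroidal morphisms and prepared morphisms}

In this section $f:X\to Y$ is a morphism of pairs, $p\in X$ and $q=f(p)$.

\begin{Definition}\label{tor}
The morphism $f$ is toroidal at $p$ if, \'etale locally at $p$, it factors through a smooth morphism
$$X\to W=Y\times_{\A^r}(\A^s\times\mathbf G_m^l).$$
Here $Y\to\A^r$ and $X\to\A^s$ are given by equations of the components of $D_Y$ at $q$ and of $D_X$ at $p$, and $\A^s\times\mathbf G_m^l\to\A^r$ is a dominant monomial map.
\end{Definition}

This is logarithmic smoothness. For varieties it gives the usual monomial forms.

Let $\Omega_X=\Omega^1_{X/\Q}(\log D_X)$. It may have infinite rank. It is flat, because $\cO_p$ is a filtered colimit of smooth $\Q[x_1,\dots,x_r]$-algebras. Put
$$T_p=\Hom(\Omega_{X,p},\hO_p).$$
This is the module of derivations of $\hO_p$ which preserve the ideals of the $D_i$. A finite $\hO_p$-module $E$ is a Matlis dual, so $\operatorname{Ext}^1(F,E)=0$ for flat $F$. In particular, every homomorphism $\Omega_{X,p}\to\hO_p/\fa$ comes from $T_p$.

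The \emph{reduction} of $\xi\in T_p$ is the induced map $\Omega_{X,p}\to k(p)$. The \emph{rank} of a subset of $T_p$ is the dimension of the span of its reductions. If $X'\to X$ is a birational morphism of pairs, we say that $\xi$ \emph{lifts} if at each $p'$ above $p$ some element of $T_{p'}$ agrees with $\xi$ on $\cO_p$. Lifts are unique, and lifting does not lower the rank.

Flat modules are torsion free, so there is an exact sequence
\begin{equation}\label{omega}
0\to f^*\Omega_Y\to\Omega_X\to Q_f\to0 .
\end{equation}
The module $Q_f$ is coherent, of projective dimension at most one. Set $\cN_f=\mathcal Ext^1(Q_f,\cO_X)$. Locally $Q_f$ is the cokernel of an injective matrix, and the torsion module $\cN_f$ is the cokernel of its transpose. Both commute with regular base change. If $e$ is the largest dimension of a generic fiber, the dimension inequality gives
\begin{equation}\label{bound}
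\dim Q_f\otimes k(p)\le\dim\cO_p+\operatorname{trdeg}_{k(q)}k(p)\le\dim Y+e.
\end{equation}
We write $\xi|_Y$ for the restriction of $\xi\in T_p$ to $\Omega_{Y,q}$.

\begin{Lemma}\label{N}
1. Restriction gives an exact sequence
$$T_p\to\Hom(\Omega_{Y,q},\hO_p)\to\hat\cN_{f,p}\to0,$$
and the classes of the elements of $T_q$ generate $\hat\cN_{f,p}$.

2. The morphism $f$ is toroidal at $p$ if and only if $\cN_{f,p}=0$.
\end{Lemma}

\begin{proof}
Apply $\Hom(-,\hO_p)$ to (\ref{omega}) to get the sequence. Likewise $\cN_f\otimes k(p)$ is dual to the finite dimensional kernel of $\Omega_{Y,q}\otimes k(p)\to\Omega_{X,p}\otimes k(p)$. The $k(q)$-valued functionals on $\Omega_{Y,q}$ span this dual, and 1 follows from Nakayama's lemma.

If $f$ is toroidal, $Q_f$ is free. Conversely, suppose that the above kernel is zero. Write the equations of $D_Y$ as $u_i=\epsilon_ix^{a_i}$, with units $\epsilon_i$. After extracting roots of units and rescaling the $x_j$, we have $\epsilon_i=1$ for a maximal linearly independent set of the $a_i$. The other $\epsilon_i$ serve as coordinates of $\mathbf G_m^l$, and we obtain $g:X\to W$. Near $g(p)$, $W$ is a pair with divisor $x_1\cdots x_s=0$.

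An element of $\Omega_W\otimes k(p)$ has the form $\alpha+\sum\lambda_j\,d\log x_j$ with $\alpha\in\Omega_Y\otimes k(p)$. If it vanishes on $X$, taking residues shows that $\lambda$ is in the span of the $a_i$. The element then comes from $\Omega_Y\otimes k(p)$, and so it is zero. Hence, if $(x,z)$ are regular parameters at $g(p)$, the $dz_i$ stay independent in $\Omega_X\otimes k(p)$, and $(x,z)$ is part of a regular system of parameters at $p$. Thus $g$ is flat with regular fiber at $p$, so it is smooth there.
\end{proof}

\begin{Definition}
Let $L$ be a monomial ideal on $X$, or zero. We call $f$ $L$-prepared at $p$ if $(\cN_f/L\cN_f)_p\cong\bigoplus\cO_p/(m_i)$ for monomials $m_1\mid m_2\mid\cdots$. Prepared means $0$-prepared. An $L$-symmetry at $p$ is a $\xi\in T_p$ such that $\xi|_Y\equiv\eta$ modulo $L$ for some $\eta\in T_q$.
\end{Definition}

By row and column operations, $f$ is $L$-prepared exactly when all Fitting ideals of $\cN_f/L\cN_f$ are monomial. For an ideal $\fa$, put
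$$\fk_p(\fa)=\{\xi\in T_p:\ \xi|_Y\equiv0\bmod\fa\}.$$

\begin{Lemma}\label{sym}
Let $\xi$ be an $L$-symmetry at $p$. If $\xi$ preserves $\fa\supset L$, then $[\xi,\fk_p(\fa)]\subset\fk_p(\fa)$. If $M\supset L$ is monomial, then $\xi$ preserves the Fitting ideals of $MQ_f/LQ_f$.
\end{Lemma}

\begin{proof}
Let $\omega\in\Omega_{Y,q}$ be of the form $dv$ or $d\log u$. Then $\xi(\omega)$ is the sum of an element from $\hO_q$ and an element of $L\hO_p$. Any $\delta\in\fk_p(\fa)$ maps both into $\fa$, so $[\xi,\delta](\omega)=\xi(\delta(\omega))-\delta(\xi(\omega))\in\fa$.

For the same reason $d(\xi(\omega))\in L\hat Q_{f,p}$. Hence the Lie derivative along $\xi$ acts on $\hat Q_{f,p}/L\hat Q_{f,p}$ and on its submodule $M\hat Q_{f,p}/L\hat Q_{f,p}$. Lift this action to a free module mapping onto the submodule. A presentation matrix $P$ then satisfies $\xi(P)=GP+PG'$ for some matrices $G$, $G'$, so $\xi$ preserves its ideals of minors.
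\end{proof}

The next lemma is our substitute for a coherent sheaf of derivations.

\begin{Lemma}\label{free}
Let $W$ be a pair of finite type over a regular local ring $(A,\fm)$. Then $\Omega_W/\fm^k\Omega_W$ is locally free over $\cO_W/\fm^k$. If $W'$ is the base change to an extension of $A$, then $\Omega_W\otimes\cO_{W'}\to\Omega_{W'}$ is locally a split injection modulo $\fm^k$.
\end{Lemma}

\begin{proof}
The module $\Omega_{A/\Q}/\fm^k$ is flat over an Artin local ring, hence free. Locally $\Omega_W$ is obtained from $\Omega_{A/\Q}\otimes\cO_W$ by adding finitely many generators and relations. So modulo $\fm^k$ it is the sum of a free module and a finitely presented one, and it is flat. The map in the second statement is injective, with flat cokernel $\Omega_{A'/A}\otimes\cO_{W'}$, which is free modulo $\fm^k$.
\end{proof}

For an ideal $I$ and $\fg\subset T_p$, let $\fg^jI\subset\hO_p$ be generated by all $\delta_1\cdots\delta_i(a)$ with $i\le j$, $\delta_1,\dots,\delta_i\in\fg$ and $a\in I$. The \emph{order} of $I$ along $\fg$ is the least $d$ with $\fg^dI=\hO_p$, or $\infty$.

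Suppose that $\tau\in\cO_p$ becomes a monomial at a point $p'$ of a blow up, and that all elements of $\tau\fg$ lift. If $e$ is a quotient of monomials at $p'$ with $eI\subset\hO_{p'}$, then
\begin{equation}\label{leibniz}
(\tau\fg)^j(eI)\supset e\tau^j\,\fg^jI.
\end{equation}
This follows by induction on $j$, since $\tau\delta(e\tau^ja)-e\tau^{j+1}\delta(a)$ is a multiple of $e\tau^ja$.

\begin{Lemma}\label{order}
Let $I\ne\cO$ be an ideal sheaf on a pair $W$, and let subsets $\fg_p\subset T_p$ be given for all $p\in W$. Suppose that there are ideal sheaves $I_j$ with $I_j\hO_p=\fg_p^jI$. Let $d$ be the least integer with $I_d=\cO$, or $\infty$. Put
$$H=I_{d-1}\quad(H=\cO\text{ if }d=\infty),\qquad K=\sum_{j\ge0}H^jI_j.$$
Let $W'\to W$ be a product of possible blow ups which makes $HK$ monomial, and to which all derivations preserving $HK$ lift. Then the elements of $H\fg_p$ and $KT_p$ lift, and $I'=K^{-1}I\cO_{W'}$ has order less than $d$ along the lifts of $H\fg_p$ at every point above $p$.
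\end{Lemma}

\begin{proof}
For $\tau\in H$ and $\delta\in\fg_p$, the derivation $\tau\delta$ preserves $H$ and maps $H^jI_j$ into $H^jI_j+H^{j+1}I_{j+1}$. An element of $KT_p$ takes values in $K\subset H$. So all these derivations preserve $H$ and $K$. Apply (\ref{leibniz}) with $\tau$ and $e^{-1}$ generating $H$ and $K$ at the given point. The result follows because $K$ is a finite sum, and the terms with $j\ge d$ lie in $H^d=H^{d-1}I_{d-1}$.
\end{proof}

\section{Principalization}

\begin{Theorem}\label{princ}
To each ideal sheaf $\fa$ on a pair $X$ one can assign a product of possible blow ups which makes $\fa$ monomial, in such a way that:
\begin{enumerate}
\item[1.] The centers lie above the locus where $\fa$ is not monomial.
\item[2.] The assignment commutes with regular morphisms, up to empty blow ups.
\item[3.] Every $\xi\in T_p$ which preserves $\fa\hO_p$ lifts, preserving all the centers.
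\end{enumerate}
\end{Theorem}

We start from the following result for smooth schemes of finite type over $\Q$, which is \cite[Theorem 3.69]{K} for the marked ideal $(\fa,1)$. There is a product of possible blow ups with centers above $V(\fa)$ which makes $\fa$ monomial, and which commutes with smooth morphisms up to empty blow ups. Call $(X,D_X,\fa)$ \emph{algebraic} if it is the pullback of such a triple by a regular morphism.

\begin{Lemma}\label{alg}
The sequence of blow ups induced on an algebraic triple does not depend on the chosen regular morphism. It has property 3 of Theorem \ref{princ}.
\end{Lemma}

\begin{proof}
Passing to a cover, we may take $X$ affine. Let $X\to V_1$ and $X\to V_2$ be two choices. By \cite{P}, both factor through a smooth $\Q$-scheme $V_3$ of finite type on which the two triples agree. The maps $\Omega^1_{V_i}\otimes k(p)\to\Omega^1_{X/\Q}\otimes k(p)$ are injective, so $V_3\to V_i$ is smooth along the image of $X$. The two sequences agree near that image, and hence on $X$.

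Suppose that $\xi\in T_p$ preserves $\fa$. Then $\exp(t\xi)$ is an automorphism of the algebraic triple on $\Spec\hO_p[[t]]$. By the first part, it lifts to each blow up and preserves the centers and the divisors. Reducing modulo $t^2$ gives the lifts of $\xi$.
\end{proof}

In the next two lemmas, $W$ is a pair of finite type over a regular local ring $(A,\fm)$, or a finite disjoint union of such pairs over different rings.

\begin{Lemma}\label{vertical}
A vertical ideal $\fb$ on $W$ can be made monomial by possible blow ups above $V(\fb)$. The sequence has property 3 of Theorem \ref{princ}, and commutes with open immersions and extensions of $A$.
\end{Lemma}

\begin{proof}
Let $\Spec R$ be a small neighborhood of a closed point $p$ of $V(\fb)$, and let $\hat R$ be the $\fb$-adic completion. A coefficient field $F\subset\hat A$ makes $R/\fb$ an $F$-algebra of finite type. Take regular parameters $x$ at $p$ which include equations of the divisor. Then $F[x]\to R/\fb$ is unramified at $p$. After shrinking, $R/\fb=R_0/\fb_0$ for an \'etale $F[x]$-algebra $R_0$.

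By \'etaleness, the quotient map lifts to a map of $F[x]$-algebras $R_0\to\hat R$. It is an isomorphism on complete local rings at $p$. Shrinking again, we may assume that $V(\fb)$ is connected and that $\fb_0$ generates $\fb/\fb^2$. Then the $\fb_0$-adic completion $\hat R_0$ is a regular domain, and $\hat R_0\to\hat R$ is surjective with kernel vanishing at $p$. So $\hat R_0\cong\hat R$. The triple on $\Spec R_0$ is defined over a finitely generated field. Hence the triple on $\Spec\hat R$ is algebraic.

Cover $V(\fb)$ by finitely many such sets, and apply Lemma \ref{alg} to $S=\coprod\Spec\hat R$. The centers lie above $V(\fb)$, so they come from a sequence on $\coprod\Spec R$. If $p$ lies in two charts, there are two surjective regular maps $S\sqcup\Spec\hO_p\to S$, and by Lemma \ref{alg} they induce the same sequence. So the sequences glue. The same comparison proves independence of the choices, property 3, and the compatibilities. For extensions we use that the maps of complete local rings are again regular \cite{An}.
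\end{proof}

\begin{Lemma}\label{embedded}
Let $C\subset W$ be a reduced closed subscheme with no component in the closed fiber, which is a possible center off the closed fiber. Then possible blow ups in the closed fiber make the strict transform of $C$ a possible center. They commute with open immersions and extensions of $A$.
\end{Lemma}

\begin{proof}
Group the components of $C$ by their codimension and by the set of $D_i$ containing them. For two groups $C_1$, $C_2$ the ideal $I_{C_1}+I_{C_2}$ is vertical, and making it monomial separates them. We then treat the groups one at a time, in lexicographic order. Replace $W$ by the intersection of the $D_i$ containing the group, with the divisor cut out by the other $D_i$. Its possible centers are possible centers of the original pair. Now $C$ has pure codimension $c$ and is transversal to all strata off the closed fiber. We may assume $c>0$.

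The rank of an ideal $I$ at $p\in V(I)$ is the dimension of the span of $dI$ in $\Omega_W\otimes k(p)$. Suppose that $I$ agrees with $I_C$ off the closed fiber and has rank at least $a$ on $V(I)$. We start with $I=I_C$ and $a=0$. If $a=c$, then $C$ lies locally in a regular subscheme of codimension $c$ transversal to the strata, and we are done. So assume $a<c$.

Let $F_p\subset\hO_p$ be generated by $I$ and the determinants $\det(\xi_i(g_j))$ of size $a+1$, with $\xi_i\in T_p$ and $g_j\in I$. It contains a power of $\fm$. Indeed, $\cO_p\to\hO_p$ is regular, so at a prime of $\hO_p$ containing $I$ but not $\fm$, the ideal $I$ defines a regular subscheme of codimension $c$ transversal to the strata. The Jacobian criterion for power series rings \cite[\S30]{M} gives a minor of size $c$ outside that prime.

By Lemma \ref{free}, the ideals $F_p+\fm^k\hO_p$ come from an ideal sheaf $F^{(k)}$, defined by the coordinates of the forms $dg_0\wedge\dots\wedge dg_a$. Near each point, $F^{(k)}=F^{(k+1)}$ for some $k$. By Nakayama's lemma and quasi-compactness, the $F_p$ therefore come from one vertical ideal $F$. If $F=\cO$, increase $a$.

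Otherwise let $\fg_p=\{\delta\in T_p:\delta(I)\subset F_p\}$. At $p\in V(F)$ choose $y_1,\dots,y_a\in I$ and $\xi_i\in T_p$ with $(\xi_i(y_j))$ the identity matrix. Then $F_p$ is generated by $I$ and the $\delta(g)$, where $g\in I$ and $\delta$ kills the $y_j$. Thus $\fg_p^1I=F_p$. The module $\Omega_W/(F\Omega_W+\cO\,dI)$ is locally the sum of a free and a finitely presented $\cO/F$-module, and $\fg_p$ maps onto its $\hO_p/F$-valued functionals. So the ideals $\fg_p^jI$, $j\ge1$, come from vertical ideal sheaves. They commute with extensions of $A$ by Lemma \ref{free}.

Apply Lemma \ref{order}, using Lemma \ref{vertical}; here $d\ge2$, so $H$ and $K$ are vertical. Let $\tau\in H$ and $\kappa\in K$ be generators at a point of $V(I')$ above $p\in V(F)$. Modulo $I'$, the matrix $(\kappa\xi_i(y_j/\kappa))$ is the identity, and $\tau\delta(g/\kappa)\equiv\tau\delta(g)/\kappa$. Hence $I'$ has rank at least $a$, and the new ideal $F'$ contains $\tau F/\kappa$. It follows that $\tau\fg_p$ lies in the new $\fg'$. So $d$ drops, and after finitely many steps $F=\cO$. Each step is trivial where the order is less than $d$, which gives compatibility with open immersions.
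\end{proof}

\begin{proof}[Proof of Theorem \ref{princ}]
On pairs $W$ obtained from $X$ by possible blow ups, consider two problems \emph{of level $i$}.
\begin{enumerate}
\item[(P)] An ideal is monomial above all points of $X$ of codimension less than $i$. Make it monomial.
\item[(E)] A reduced closed subscheme is a possible center above these points, and its generic points lie above them. Make its strict transform a possible center.
\end{enumerate}
We solve both by descending induction on $i$, with centers above the closed image $B\subset X$ of the bad locus. There is nothing to do if $i>\dim X$.

Let $\Sigma$ be the finite set of points of $B$ of codimension $i$. Over $\coprod_{y\in\Sigma}\Spec\cO_y$, problem (E) is solved by Lemma \ref{embedded}. Problem (P) is solved there by Lemma \ref{vertical}, after removing the largest monomial factor. Take the centers of this local solution in turn. The closure of each is a problem (E) of level $i+1$. Solve it, which changes nothing above $\Sigma$, and blow up the strict transform. At the end the original problem has level $i+1$, and we solve that.

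Problem (P) of level 1 on $X$ gives the required sequence and property 1. Under a regular morphism, the new $\Sigma$ consists of the generic points of the fibers over $\Sigma$, and their local rings are extensions of the $\cO_y$. This gives 2. Property 3 follows from 2 as in Lemma \ref{alg}.
\end{proof}

To \emph{principalize} an ideal will mean to apply Theorem \ref{princ}. Given $f:X\to Y$ and an ideal $\fa$ on $Y$, to principalize $\fa$ \emph{on the target} means to do so on $Y$, and then to principalize on $X$ the pullbacks of the ideals of the successive centers. This yields a morphism of pairs $X'\to Y'$. Property 3 gives:
\begin{equation}\label{follow}
\parbox{0.82\textwidth}{if $\xi\in T_p$ and $\xi|_Y=b\zeta$, where $b\in\hO_p$ and $\zeta\in T_q$ preserves $\fa$, then $\xi$ lifts to $X'$.}
\end{equation}

A toroidal ideal is locally the pullback of a torus invariant ideal by a regular morphism to $\A^r$. Property 2, applied to this morphism and to the torus action, shows that its centers are unions of strata. So principalizing a toroidal ideal on the target blows up only strata on both sides. Such blow ups pull back $\Omega_X$, $\Omega_Y$ and $\cN_f$ isomorphically, and all derivations lift to them.

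\section{Preparation}

Theorem \ref{prep} is the case $L=0$ of the following proposition.

\begin{Proposition}\label{prepL}
Let $f:X\to Y$ be a morphism of pairs, and let $L$ be a monomial ideal on $X$, or zero. There is a sequence of principalizations on $X$ after which $f$ is $L$-prepared. No center lies above a point where $f$ was $L$-prepared, and all $L$-symmetries lift. The sequence commutes with surjective regular base change on $Y$.
\end{Proposition}

\begin{proof}
Suppose that $\fk_p(L)$ has rank at least $h$ at every point $p$ where $f$ is not $L$-prepared. We use descending induction on $h$; the construction itself will not depend on $h$. Such points lie in $V(L)$, so by (\ref{bound}) there are none if $h>\dim Y+e$. The hypothesis on $h$ survives any blow ups with the stated properties.

We carry along a monomial ideal $M\supset L$ for which $f$ is $M$-prepared, starting with $M=\cO$. Write $L=Mn$ and $\cN=\cN_f$. Let $t(p)$ be the minimal number of generators of $(M\cN/L\cN)_p$, and let $t$ be its maximum. We stop when $f$ is $L$-prepared, which is the case if $t=0$. Otherwise put
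$$I=\operatorname{Fitt}_{t-1}(M\cN/L\cN),$$
so that $V(I)$ is the set where $t(p)=t$.

\medskip\noindent{\bf Step 1. A local form.}
Let $p\in V(I)$, and let $m$ generate $M_p$. Let $P$ be a matrix presenting $\cN_p$ whose transpose presents $Q_{f,p}$. Since $f$ is $M$-prepared, there is a basis $e_i$ in which the image of $P$ plus the multiples of $m$ is $\bigoplus m_i\cO_pe_i$, with monomials $m_i\mid m$. If $m/m_i$ is not a unit, the image of $P$ contains an element $m_i(e_i+(m/m_i)v_i)$. Use the elements in parentheses as new basis vectors and split them off. What remains of $P$ is divisible by $m$. Splitting off also the unit entries of the quotient, we reach
\begin{equation}\label{form}
P=\operatorname{diag}(m_1,\dots,m_r)\oplus mB,\qquad m_i\mid m,
\end{equation}
where $B$ is a $t\times s$ matrix with entries in the maximal ideal. The ideal $I_p$ is generated by $n$ and the entries of $B$. It equals $\operatorname{Fitt}_{s-1}(MQ_f/LQ_f)_p$, so $L$-symmetries preserve it by Lemma \ref{sym}. We note two consequences of (\ref{form}).

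(a) If $f$ is $L$-prepared at $p$, then $I_p$ is monomial and $f$ is $MI$-prepared at $p$. Indeed, by the Krull--Schmidt theorem the summand $\coker(mB)/L$ of $\cN_p/L\cN_p$ is a sum of $t$ cyclic modules defined by a chain of monomial ideals, and $MI$ is the largest of these.

(b) If $f$ is not $L$-prepared at $p$, then $\fk_p(MI)$ has rank at least $h+1$. Its rank is at least $s$, since $Q_{f,p}$ maps onto $(\cO_p/MI)^s$. On the other hand, $n$ is not a unit at $p$, so the reductions of $\fk_p(L)$ vanish on the summands $\cO_p/(m_i)$ of $Q_{f,p}$. Hence $\fk_p(L)$ has rank at most $s$. Equality would force $mB\equiv0$ modulo $L$, and then $f$ would be $L$-prepared at $p$. Thus $h<s$.

\medskip\noindent{\bf Step 2. The blow ups.}
For all $p$, put $\fg_p=\fk_p(MI)$. It maps onto $\Hom(Q_{f,p},\hO_p/MI)$. So the ideals $\fg_p^jI$ come from ideal sheaves $I_j$, which commute with regular base change. By Lemma \ref{sym}, $L$-symmetries preserve them. Let $d\ge1$ be the least integer with $I_d=\cO$, or $\infty$. Put $H=I_{d-1}$, with $H=\cO$ if $d=\infty$, and
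$$K=n+\sum_{j\ge0}H^{j+1}I_j\subset H.$$
As in Lemma \ref{order}, the elements of $H\fg_p$ and of $KT_p$ preserve $H$ and $K$. So do the $L$-symmetries. Principalize $HK$ and put $M'=MK\supset L$. The $L$-symmetries and the elements of $H\fg_p$ and $K\fk_p(M)$ lift to $M'$-symmetries, and the last two sets lift into $\fk(M')$.

We check that $\fk_{p_1}(M')$ has rank at least $h+1$ at every point $p_1$ where the new morphism is not $M'$-prepared. Let $p$ be the image of $p_1$. Nothing has changed outside $V(K)$, so $p\in V(K)\subset V(I)$. If $f$ were $L$-prepared at $p$, then (a) would give $I_j=I$ at $p$ for all $j$. Hence $d=\infty$ and $K_p=I_p$, and $p_1$ would be $M'$-prepared. So $f$ is not $L$-prepared at $p$.

If $d=\infty$, all of $\fg_p$ lifts, and (b) gives the claim. If $d<\infty$, then $p\in V(H)$ because $K\supset H^{d+1}$. So there are $\delta\in\fg_p$ and $y\in H$ with $\delta(y)$ a unit. Let $\tau\in H$ generate $H$ at $p_1$. Then $\tau\delta(y)$ generates the monomial ideal $H\hO_{p_1}$. A derivation with zero reduction maps this ideal into its product with the maximal ideal, so $\tau\delta$ has nonzero reduction at $p_1$. This reduction vanishes on $\Omega_{X,p}$, where the reductions of $\fk_p(L)$ have rank at least $h$. The claim follows.

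By induction on $h$ we can now make the morphism $M'$-prepared. Call the result $f':X'\to Y$. All the derivations listed above lift to $X'$, and no center lies above an $L$-prepared point or above $X-V(I)$.

\medskip\noindent{\bf Step 3. The pair $(t,d)$ drops.}
Let $p'\in X'$ lie above $p\in V(I)$, and let $\tau\in H$, $\kappa\in K$ be generators at $p'$. By Lemma \ref{N} there are $\theta_1,\dots,\theta_t\in\Hom(\Omega_{Y,q},\hO_p)$ whose classes are the standard generators of $\coker(mB)$. Every $\theta$ is a combination of these plus an element $\theta_0$ with $m\theta_0=\xi|_Y$ for some $\xi\in\fk_p(M)$. Since $\kappa\xi$ lifts, Lemma \ref{N} shows that $M'\hat\cN_{f',p'}$ is generated by the $t$ classes $\epsilon_j=m\kappa[\theta_j]$. So $t$ does not increase.

Suppose that it is unchanged, and that $p'$ lies in $V(I')$ for the new ideal $I'$. For each column $(b_j)$ of $B$ we have $\sum mb_j\theta_j=\delta|_Y$ with $\delta\in\fg_p$. Since $\tau\delta$ lifts, $\sum(\tau b_j/\kappa)\epsilon_j=0$. The ideal $I'$ contains the coefficients of all relations among the $\epsilon_j$ in $M'\cN_{f'}/L\cN_{f'}$. Therefore
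$$I'\supset\kappa^{-1}(n+\tau I).$$
In particular $\tau\fg_p\subset\fk_{p'}(M'I')$. By (\ref{leibniz}), the new ideal $I'_j$ contains $\kappa^{-1}\tau^{j+1}I_j$. The terms of $K$ with $j\ge d$ lie in the term with $j=d-1$. Hence $I'_j$ is the unit ideal at $p'$ for some finite $j<d$.

Thus $(t,d)$ decreases lexicographically, and repeating Step 2 terminates. The numbers $t$, $d$ and all the ideals used are compatible with surjective regular base change.
\end{proof}

\section{Toroidalization}

Let $Y^0$ be the original target, and let $f:X\to Y$ be the morphism reached at some moment of the construction. Let $B\subset Y^0$ be the closure of the image of the support of $\cN_f$, and let $\Sigma$ be the set of generic points of $B$. We will make $f$ toroidal above $\Sigma$.

We describe the construction after base change to $(A,\fm)=\cO_{Y^0,y}$, simultaneously for all $y\in\Sigma$. There $f$ is toroidal off the closed fiber. Whenever we principalize a vertical ideal, we mean that we principalize, on the global scheme, the ideal of the schematic closure of the subscheme it defines. We begin by principalizing the ideal of $B$ on the target, so that $\fm\cO_Y$ is monomial from now on.

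\begin{Definition}
A radius of $Y$ is a birational morphism of pairs $\pi:Y\to Z$ over $A$, together with a vertical monomial ideal $\rho$ on $Y$ such that $\rho\cN_\pi=0$. It is a radius of $f$ if also $\rho\cN_{\pi f}=0$. For $q\in Y$ put
$$\fg_q(\rho)=\{\zeta\in T_q:\ \zeta|_Z\equiv0\bmod\rho\}.$$
\end{Definition}

Let $r$ be a local generator of $\rho$. By Lemma \ref{N}, restriction identifies $\fg_q(\rho)$ with $r\Hom(\Omega_{Z,\pi(q)},\hO_q)$. For a radius of $f$, every $\zeta\in\fg_q(\rho)$ extends to some $\xi\in T_p$ at each $p$ above $q$. Indeed $\zeta|_Z$ extends, and $\pi$ is birational. Conversely, to prove that $\rho$ is a radius it suffices to extend the derivations $r\eta$, for $\eta\in T_{\pi(q)}$.

\begin{Lemma}\label{D}
For a radius $\rho$ of $Y$ and a vertical ideal $J$, there is an ideal sheaf $\cD_\rho J$ whose completions are the ideals $\fg_q(\rho)^1J$. It commutes with extensions of $A$.
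\end{Lemma}

\begin{proof}
The modules $Q_\pi$ and $\cN_\pi$ are presented by a square matrix and its transpose, so $\rho Q_\pi=0$. Thus $r\,dg\in\pi^*\Omega_Z$ for $g\in J$. If $\zeta|_Z=r\theta$, then $\zeta(g)=\theta(r\,dg)$. So $\cD_\rho J$ is generated by $J$ and the coordinates of the $r\,dg$ in $\pi^*\Omega_Z/J\pi^*\Omega_Z$. Now use Lemma \ref{free}.
\end{proof}

We write $\cD$ for this operator when $Z=Y$ and $\rho=\cO$.

Suppose that $f$ is prepared. The annihilator $c$ of $\cN_f$ is then a vertical monomial ideal on $X$. We need an ideal on $Y$ which detects $c$. For a vertical ideal $J$ on $Y$, let $\Theta(J)$ be the largest ideal on $Y$ whose pullback lies in the integral closure of
$$\sum_{j\ge1}c^j\,(\cD^jJ)\,\cO_X .$$
Call $J$ \emph{good} if $J\subset\Theta(J)$. Sums of good ideals are good, so if there is one, there is a largest one.

\begin{Lemma}\label{largest}
The existence of a good ideal, and the largest good ideal $J$, are compatible with extensions of $A$. If $\rho$ is a radius of $f$, then every $\fg_q(\rho)$ preserves $J$.
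\end{Lemma}

\begin{proof}
Integral closure of ideals commutes with regular base change \cite[\S19.5]{HS}. So $\Theta$ commutes with an extension $A\to A'$, and good ideals stay good. Let $J'$ be good over $A'$. As $A'/\fm^kA'$ is free over $A/\fm^k$, there is a smallest ideal $J_0$ on $Y$ with $J_0A'\supset J'$. Then $J'\subset\Theta(J')\subset\Theta(J_0)A'$, so $J_0\subset\Theta(J_0)$. This proves the first assertion.

Let $\tilde J=\bigcup_i\cD_\rho^iJ$. Take $p\in X$ above $q$ and $\zeta\in\fg_q(\rho)$, with extension $\xi\in T_p$. Then $\zeta$ preserves $\tilde J$, hence all $\cD^j\tilde J$. So $\xi$ preserves $\sum_{j\ge1}c^j\cD^j\tilde J$. It also preserves the integral closure of this ideal, as one sees from the automorphism $\exp(t\xi)$ of $\hO_p[[t]]$. That closure contains $J$, and therefore contains $\tilde J$. Thus $\tilde J$ is good and $\tilde J=J$.
\end{proof}

Good ideals may exist only after strata are blown up. We define the necessary ideals on the global scheme $Y$, with $D_Y=D_1+\dots+D_l$. Let $U$ be the largest open set above which $f$ is flat and toroidal. For $0\ne a\in\{0,\dots,k\}^l$, take the ideal $\sum_{a_i>0}I_{D_i}^{a_i}$, and replace it by the unit ideal along those connected components of its zero set which meet $U$. Call the result $\mathfrak q_a$. Let $E_k$ be the product of the ideals $\bigcap_{a\in S}\mathfrak q_a$, over all sets $S$ of such vectors.

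The ideal $E_k$ is toroidal and trivial on $U$. Suppose that an ideal of $\cO_q$ is generated by monomials with exponents at most $k$ and has no zeros in $U$. Its decomposition into irreducible ideals shows that it is a factor of $E_k$ at $q$.

\begin{Lemma}\label{exist}
Suppose that $f$ is prepared. For all large $k$, a good ideal exists after $E_k$ is principalized on the target.
\end{Lemma}

\begin{proof}
We work over $A$. By the flattening theorem \cite[5.2.2]{RG} and Theorem \ref{princ}, there is a pair $\sigma:Y'\to Y$, the blow up of an ideal $G_*$ trivial on $U$, with these properties: the strict transform of $X$ is flat over $Y'$, and $\sigma^{-1}(Y-U)\subset D_{Y'}=\sum_{i\ge1}D'_i$. Let $X'$ be the normalization of this strict transform. Put $D'_0=0$ and $G_i=\sigma_*(G_*^N\cO_{Y'}(-D_i'))$, with $N$ so large that $G_i$ generates $G_*^N\cO_{Y'}(-D_i')$. Let $G=\prod_{i\ge0}G_i$.

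Let $\nu$ be a discrete valuation of the function field of a component of $X$, with a center on $X$ and $\nu(c)>0$. Let $p,q,p',q'$ be its centers on $X,Y,X',Y'$, and write $c$ also for a local generator. The module $Q_{f,p}$ has a summand $\cO_p/(c)$. Lift its generator to $\Omega_{X,p}$ and multiply by $c$. This gives $\omega\in\Omega_{Y,q}\otimes\cO_p$ with $\omega/c\in\Omega_{X,p}$. The reduction of $\omega$ is nonzero, since it represents a nonzero element of $\operatorname{Tor}_1(Q_{f,p},k(p))$. Choose $\eta\in T_q$ such that $\eta(\omega)$ is a unit.

We claim that $\omega/c\in\Omega_{Y',q'}\otimes\cO_{p'}$. This module is flat over a normal domain, so it suffices to check at the prime divisors $E$ on which $c$ vanishes. By flatness, $E$ dominates a divisor of $Y'$. That divisor lies above $Y-U$, so it is a component $F$ of $D_{Y'}$. For the extension of discrete valuation rings $\cO_F\subset\cO_E$, the map of logarithmic differentials is injective modulo the maximal ideal. Indeed, it is injective on the differentials of the residue fields, and it multiplies residues by the ramification index. Its cokernel is therefore torsion free. Since $\omega/c$ is a logarithmic form at $E$, the claim follows.

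The module $\Omega_{Y',q'}$ is generated by $\Omega_{Y,q}$ and forms $d\log(g/g_0)$, where $g_0\in G_0$ generates $G_0\cO_{q'}$ and $g\in G_i$ generates $G_i\cO_{q'}$ for some $i$. Evaluate $\eta$ on $\omega/c$, in the completion at $\nu$. We find such a generator $g$ of some $G_i$ with $\nu(\eta g)+\nu(c)\le\nu(g)$.

For a nonzero function $g$, let $\deg g$ be the largest $j$ at which $\nu(\eta^jg)+j\nu(c)$ is minimal. By Gauss's lemma for the series $\exp(t\eta)g$, this degree is additive on products. It vanishes on monomials. Multiplying the above $g$ by generators of the other $G_i$, we obtain
\begin{equation}\label{deg}
g\in G\quad\text{with}\quad\nu(g)=\nu(G),\quad\deg g\ge1.
\end{equation}
This property survives blow ups of strata and division of $G$ by a monomial ideal. Since $G$ is monomial on $U$, we may assume that it is trivial on $U$.

For $q\in Y$, let $\mathfrak e_q$ be the smallest ideal generated by monomials which contains $G_q$. Its generators can be read off at the generic point of the smallest stratum through $q$. So their exponents are at most $k$ for all $q$, if $k$ is large. An ideal of $\hO_q$ preserved by $T_q$ is generated by monomials, as one sees from the logarithmic coordinate derivations. Hence $\mathfrak e_q\hO_q=\bigcup_jT_q^jG$.

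After $E_k$ is principalized, each $\mathfrak e_q$ becomes monomial. Divide $G$ by its largest monomial factor. By (\ref{leibniz}), it now has finite order along $T_q$ at every point $q$. Let $\mathfrak n$ be a positive power of $\fm\cO_Y$ with $\mathfrak n\cO_X\subset c$. Choose $d\ge1$ with $\cD^d(G+\mathfrak n)=\cO$. As $\mathfrak n$ is monomial, $I=G+\mathfrak n^d$ also satisfies $\cD^dI=\cO$. Put
$$J=\sum_{i=0}^d\mathfrak n^i\cD^iI.$$
The terms with $i\ge1$, including $\mathfrak n^d$, lie in $\mathfrak n\cD J\subset\Theta(J)$. By (\ref{deg}), for each $\nu$ there is $j\ge1$ with $\nu(G)\ge\nu(\cD^jJ)+j\nu(c)$; this is trivial if $\nu(c)=0$. The valuative criterion for integral closure gives $G\subset\Theta(J)$. So $J$ is good.
\end{proof}

\begin{Lemma}\label{round}
There is a sequence of principalizations, called a round, which leads from $f$ to $f':X'\to Y'$ and has the following properties.
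\begin{enumerate}
\item[1.] There is a radius $(Y'\to Y,\rho)$ of $f'$ such that $\fg_{q'}(\rho)$ has positive rank at every $q'\in V(\rho)$.
\item[2.] If $\rho_0$ is a radius of $f$, then the elements of $\fg_q(\rho_0)$ lift to $Y'$, and $\rho_0$ is a radius of $f'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Make $f$ prepared by Proposition \ref{prepL}. Principalize $E_k$ on the target, for the least $k$ which yields a good ideal above every point of $\Sigma$. This does not change logarithmic differentials, and we keep the notation $f:X\to Y$. Let $J$ be the largest good ideal.

We construct successive morphisms $X'\to Y'$ above $f$, together with a radius $(Y'\to Y,\rho)$ of $Y'$, a vertical ideal $I$ on $Y'$ and a vertical monomial ideal $b$ on $X'$. They will satisfy:
\begin{enumerate}
\item[(i)] $J\cO_{Y'}$ is $I$ times a monomial ideal.
\item[(ii)] $\fg_{q'}(\rho)$ has positive rank at all $q'\in V(\rho)$.
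\item[(iii)] $b\rho$ annihilates $\cN_{X'\to Y}$, and at each point either $b=\cO$ or $b\rho=c$.
\end{enumerate}
Start with $\rho=\cO$, $I=J$ and $b=c$. Suppose that $I\ne\cO$. Form $d$, $H$ and $K$ as in Lemma \ref{order}, from $I_j=\cD_\rho^jI$. First principalize $b+H\cO_{X'}$ on $X'$, and call the resulting monomial ideal $s$. Then principalize $HK$ on the target, and call the result $X''\to Y''$. Put
$$\rho'=\rho H,\qquad I'=K^{-1}I,\qquad b'=s^{-1}b.$$
Clearly (i) persists. By Lemma \ref{order}, $H\fg(\rho)$ lifts. So $\rho'$ is a radius of $Y''$, and $I'$ has order less than $d$ along $\fg(\rho')$.

Outside $V(H)$, condition (ii) persists because $\fg(\rho)$ lifts. At a point of $V(H)$ there are $\delta\in\fg(\rho)$ and $z\in H$ with $\delta(z)$ a unit. If $\tau\in H$ generates $H$ at a point above it, then $\tau\delta$ has nonzero reduction there, as in Step 2 of Section 5. This proves (ii).

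For (iii), we use the names of the monomial ideals for local generators. Let $\eta\in T_q$. Then $\rho\eta$ extends to $\zeta\in\fg_{q'}(\rho)$, and $b\rho\eta$ extends to $\xi\in T_{p'}$, with $\xi|_{Y'}=b\zeta$. The derivation $\xi$ preserves $b+H\cO_{X'}$, so it lifts through the first principalization. For $\tau\in H$, the derivation $(\tau/s)\xi$ restricts to $(b/s)\tau\zeta$, and $\tau\zeta$ preserves $HK$. By (\ref{follow}) it lifts to $X''$. So $b'\rho'$ annihilates $\cN_{X''\to Y}$. At each point of $X''$, either $s=b$ and $b'=\cO$, or $s=H$ and $b'\rho'=b\rho$. The first case holds wherever $b=\cO$. This proves (iii).

Since $d$ drops, we arrive at $I=\cO$. Then $J\cO_{Y'}$ is monomial, and (\ref{leibniz}) gives $\rho^j\cD^jJ\subset J\cO_{Y'}$ for all $j$. Suppose that $\nu(\rho)<\nu(c)$ for the valuation $\nu$ of a prime divisor of $X'$. Then $\nu(c^j\cD^jJ)>\nu(J)$ for all $j\ge1$, contrary to $J$ being good. Hence $\rho\cO_{X'}\subset c\cO_{X'}$. Now (iii) forces $b=\cO$ everywhere, so $\rho$ is a radius of $f'$. This proves 1.

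For 2, take $\zeta\in\fg_q(\rho_0)$ and its extensions $\xi$ at the points of $X$ above $q$. Each $\xi$ is a $0$-symmetry, so it lifts through the preparation. Both lift through blow ups of strata. So $\rho_0$ is still a radius when $J$ is chosen, and $\zeta$ preserves $J$ by Lemma \ref{largest}. Inductively, $\zeta$ preserves each $I$. By Lemma \ref{sym}, applied to $Y'\to Y$, it preserves the $\cD_\rho^jI$, and hence $H$ and $K$. Then $\xi$ preserves $b+H\cO_{X'}$. By Theorem \ref{princ} and (\ref{follow}), both lift at every step. Lemma \ref{N} shows that $\rho_0$ is a radius of $f'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Repeat rounds until the morphism is toroidal above $\Sigma$. To see that this happens, let $f_j:X_j\to Y_j$ be the result of $j$ rounds, and let $(Y_j\to Y_{j-1},\rho_j)$ be the radius made in round $j$. Suppose that $f_n$ is not toroidal at a point $p$ above $\Sigma$, and let $q=f_n(p)$.

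Each $\rho_j$ with $j\le n$ is a radius of $f_n$. If $\rho_j$ were trivial at $q$, then $\Omega_{Y_n}$ would be the pullback of $\Omega_{Y_{j-1}}$ at $q$, and $\cN_{f_n,p}$ would vanish. So $q\in V(\rho_j)$. By Lemma \ref{round} there is $\zeta_j\in T_q$ whose reduction vanishes on $\Omega_{Y_{j-1}}$ but not on $\Omega_{Y_j}$. The images of $\Omega_{Y_0},\dots,\Omega_{Y_n}$ in $\Omega_{Y_n}\otimes k(q)$ therefore span a strictly increasing chain of subspaces. By (\ref{bound}), applied to $Y_n\to Y_0$, we get $n\le\dim Y^0$.

Above $Y^0-B$, only the ideals $E_k$ have caused blow ups. These are blow ups of strata, so the morphism is still toroidal there. The image of the nontoroidal locus is now a constructible subset of $B-\Sigma$, so its closure is strictly smaller than $B$. By noetherian induction we reach a toroidal morphism.

The ideals $E_k$ are trivial above the set $U$ of the theorem, and all centers which do not come from them lie above the complement of $V$. This gives 1 and 2.

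For 3, the sets $B$ and $U$ and the ideals $E_k$ commute with surjective regular base change. The new $\Sigma$ consists of the generic points of the fibers over $\Sigma$. It maps onto $\Sigma$, and its local rings are extensions of the rings $A$. By Lemmas \ref{D} and \ref{largest}, the integers $k$ and $d$ are unchanged and the vertical ideals pull back. So do their schematic closures, because the fibers are regular. Theorem \ref{princ} and Proposition \ref{prepL} now give 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{singular}]
By \cite{T1}, $X$ and $Y$ can be resolved by blowing up regular centers above their singular loci. Principalize on the resolution of $X$ the pullbacks of the successive centers used for $Y$. Then apply Theorem \ref{main}, with empty divisors, to the resulting morphism.
\end{proof}

\section{Birational morphisms of 3-folds}

The following lemma is classical for varieties.

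\begin{Lemma}\label{fan}
Let $f:X\to Y$ be a proper birational toroidal morphism of pairs. Let $u_1,\dots,u_r$ be the equations of $D_Y$ at a point $q$. Over $\Spec\cO_q$, the morphism $f$ is the pullback by $u$ of the toric morphism given by a regular subdivision of $\mathbf R^r_{\ge0}$.
\end{Lemma}

\begin{proof}
At $p\in f^{-1}(q)$, the chart of Definition \ref{tor} is \'etale and $s+l=r$. Let $\sigma_p$ be the image in $\mathbf R^r$ of the cone of $\A^s\times\mathbf G_m^l$, and let $U_{\sigma_p}$ be its toric variety. The map to the normal scheme $\Spec\cO_q\times_{\A^r}U_{\sigma_p}$ is birational and quasi-finite at $p$. It is thus a local isomorphism, which sends $p$ into the closed orbit. In particular $\sigma_p$ is regular.

If $w$ is in the relative interior of a face of $\sigma_p$, the center on $X$ of the monomial valuation in $u$ with weights $w$ determines that face. So the $\sigma_p$ and their faces form a fan. Every positive $w$ is the value of $u$ at a valuation centered at $q$, so by properness the fan covers the orthant. The map to the corresponding modification is a proper birational local isomorphism, hence an isomorphism.
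\end{proof}

\begin{proof}[Proof of Corollary \ref{factor}]
Apply Theorem \ref{main} with empty divisors. The resulting divisors lie above $Y-U$. Blow up strata of $Y_1$ to subdivide its cone complex barycentrically, and principalize their pullbacks on $X_1$. Now any two cones of $Y_1$ meet in a single face. By Lemma \ref{fan}, $X_1$ is given by a regular subdivision of this complex. Blow ups of strata correspond to ordinary star subdivisions.

By \cite[Theorem 2]{TZ}, two regular fans in $\mathbf Z^3$ with the same support have a common refinement, obtained from each by ordinary star subdivisions. Apply this to the two subdivisions of each maximal cone $\sigma$ of $Y_1$ in turn.

A cone $\sigma'$ treated earlier meets $\sigma$ in one face, of dimension at most two. Each cone in the common subdivision of $\sigma'$ has at most one two dimensional face in $\sigma\cap\sigma'$. It is replaced by the join of the final subdivision of that face with its remaining ray, if any. This is the same on both sides, so agreement on $\sigma'$ is kept. At the end the two subdivisions coincide, and they define $Z$.
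\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Let $q$ lie on a line $\ell\subset\mathbf P^3$. Blow up $\ell$, with exceptional divisor $E$, and then blow up three points of the fiber $F$ of $E\to\ell$ over $q$. This gives $X$. Two planes through $\ell$ define a toroidal structure for $f$ above $\mathbf P^3-\{q\}$.

Suppose that a toroidalization (\ref{square}) changes nothing above this open set. Let $E_1\subset X_1$ and $\ell_1\subset Y_1$ be the strict transforms of $E$ and $\ell$, and let $q_1\in\ell_1$ be the point above $q$. By Lemma \ref{fan}, $f_1$ is toric near $q_1$, and its exceptional divisor $E_1$ is a toric divisor. So the fiber of $E_1\to\ell_1$ over $q_1$ is a chain of rational curves.

But $E_1$ dominates the blow up of $E$ at the three points. The strict transform of $F$ therefore meets the rest of the fiber in at least three points. This is a contradiction.
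\end{proof}

\end{document}
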